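\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Evans--Krylov theorem for integro-differential operators with
singular L\'{e}vy measures and the controlled martingale problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Classical solvability and Schauder estimates are proved for parabolic and
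elliptic Bellman equations built from arbitrary nondegenerate L\'{e}vy
measures of order $\alpha \in (0,2)$. The measures may be nonsymmetric,
singular, or purely atomic, and no Harnack or Krylov--Safonov estimate is
used. For $\alpha \geq 1$ and measures that are nondegenerate in every
half-space, the gain of regularity beyond the order $\alpha $ is shown to be
proportional to the ellipticity ratio, and this order is optimal. As an
application, the value function of the controlled martingale problem is shown
to be a classical solution.

MSC classes: 45K05, 35B65, 35R09, 93E20
\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem for the Bellman equation
\begin{eqnarray}
\partial _{t}u(t,x) &=&\sup_{\theta \in \Theta }\left[ L^{\theta
}u(t,x)+f^{\theta }(t,x)\right] ,\quad (t,x)\in E=[0,T]\times \R^{d},
\label{bell} \\
u(0,x) &=&g(x),  \notag
\end{eqnarray}
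in H\"{o}lder classes. Here $\Theta $ is any nonempty set, and each
$L^{\theta }=A^{\theta }+B^{\theta }$ is an operator of order
$\alpha \in (0,2)$ with a lower order part $B^{\theta }$. With its coefficients
frozen at a point, the principal part $A^{\theta }$ has the form
\begin{equation}
A\varphi (x)=\int \left[ \varphi (x+y)-\varphi (x)-\chi _{\alpha }(y)(\nabla
\varphi (x),y)\right] \nu (dy)+1_{\alpha =1}(b,\nabla \varphi (x)),
\label{op}
\end{equation}
where $\chi _{\alpha }(y)=1_{\alpha >1}+1_{\alpha =1}1_{|y|\leq 1}$. Our
ellipticity assumption on the L\'{e}vy measure is
\begin{equation}
\nu \left( |y|>r\right) \leq Kr^{-\alpha },\qquad \nu \left(
|(y,e)|>r\right) \geq \eta r^{-\alpha },\qquad r>0,\ |e|=1.  \label{ell}
\end{equation}
Thus $\nu $ may be carried by a narrow cone, by finitely many lines, or by a
countable set, and different controls may have mutually singular measures. A
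basic example is the control of $dX_{t}=G^{\theta _{t}}(t,X_{t-})dZ_{t}$,
where $G^{\theta }$ are invertible matrices and the components of $Z$ are
independent $\alpha $-stable processes.

In \cite{MP14}, Mikulevi\v{c}ius and Pragarauskas solved the linear problem in
Sobolev classes, together with the martingale problem, for
$\nu =m(t,x,y)|y|^{-d-\alpha }dy$ with a bounded $m$ that is measurable in $y$
and may vanish on a large set. For later $L_{p}$-results see \cite{DJK,CKP}.
In \cite{RS,FR}, H\"{o}lder estimates for linear equations were obtained for
general symmetric L\'{e}vy measures of order $\alpha $. So the linear theory
does not need a pointwise lower bound on the kernel.

The integro-differential Bellman equation was studied by the authors of
\cite{MP14} in \cite{MP96}. The central question for (\ref{bell}) is whether
its solution has more than $\alpha $ derivatives, so that it is classical. For
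second order equations this is the theorem of Evans \cite{Ev} and Krylov
\cite{Kr}. In \cite{CS11}, Caffarelli and Silvestre proved the nonlocal
version for symmetric kernels that are smooth in $y$ and satisfy
\begin{equation}
\nu (dy)=m(y)\frac{dy}{|y|^{d+\alpha }},\qquad 0<\lambda \leq m\leq \Lambda .
\label{comp}
\end{equation}
In \cite{Se}, Serra removed the smoothness in $y$. Variable coefficients were
treated in \cite{Se,JiX}, and nonsymmetric parabolic equations in
\cite{DZ,DJZ}. All these papers assume (\ref{comp}). They rest on estimates of
Krylov--Safonov type, and the exponent they give is not explicit. In \cite{SS},
H\"{o}lder estimates of the solution and of its gradient were proved when the
lower bound in (\ref{comp}) holds on a fixed portion of each annulus. To our
knowledge, no Evans--Krylov theorem has been available for the degenerate
kernels of \cite{MP14} or for singular measures. In the latter case the Harnack
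inequality can fail even for one operator with constant coefficients (see
\cite{BC}).

We prove the Evans--Krylov theorem under (\ref{ell}), with the usual bound on
the drift if $\alpha =1$. If the data are $\beta $-H\"{o}lder continuous and
$\beta <\beta _{0}$, then (\ref{bell}) has a unique solution of class
$C^{\alpha +\beta }$. Viscosity solutions of the elliptic equation in a ball
are of the same class. For $\alpha <1$ one can take
$\beta _{0}=\alpha \wedge (1-\alpha )$. If $\alpha \geq 1$ and the lower bound
in (\ref{ell}) holds for half-spaces, as it does for all symmetric measures,
then one can take
\begin{equation*}
\beta _{0}=c(\alpha )\,\eta /K,
\end{equation*}
and this order of magnitude cannot be improved. The last statement appears to
be new even under (\ref{comp}). We work with H\"{o}lder data because the
$L_{p}$ maximum estimate can fail for kernels measurable in $x$ (see
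\cite{JXu}). Two limitations should be noted. Our coefficients are H\"{o}lder
continuous in $t$ as well as in $x$, and, unlike those in \cite{CS11}, our
constants are not uniform as $\alpha \rightarrow 2$.

As in \cite{Si,Se}, a scaling argument reduces the estimate to a Liouville
theorem, and it is the proof of that theorem which is new. We retain only one
property of the translation invariant equation: for every point $z$ there is an
operator $A$ such that $(A-\partial _{t})u$ attains its maximum at $z$. First we
show that an entire function with this property and a finite
$C^{\alpha +\beta }$ seminorm is convex in $(t,x)$ (Lemma \ref{convex}). The
idea of translating to an extremal point comes from the Choquet--Deny theorem
\cite{CD}. For a convex function, the contributions to $Au$ of jumps of
different sizes have the same sign. They add up over the scales, and this
forces a growth faster than $r^{\alpha +\beta }$ (Proposition \ref{liouville}).
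Convex blow-up limits were used for obstacle problems in \cite{CRS}.
Semiconvexity for Bellman equations with regular kernels was obtained in
\cite{CDV,RTW} by the Bernstein method.

The main theorems are formulated in Section 2. Section 3 contains the Liouville
theorem, and Section 4 the proofs of the main theorems. The optimality of the
exponent is shown in Section 5. Section 6 deals with the controlled martingale
problem.

\section{Notation and main results}

Points of $\R^{d+1}$ are written $z=(t,x)$ and $h=(s,y)$. We set
\begin{equation*}
\Vert z\Vert =|t|^{1/\alpha }\vee |x|,\qquad Q_{r}=\{\Vert z\Vert \leq
r\},\qquad \delta _{h}u=u(\cdot +h)-u,
\end{equation*}
and $\B_{r}=\{x\in \R^{d}:|x|<r\}$. A vector $y\in \R^{d}$ is identified with
$(0,y)$, and a function on $\R^{d}$ with a function on $\R^{d+1}$ that does not
depend on $t$. The symbol $\nabla $ stands for the gradient in $x$.

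Let $\beta _{\ast }=\alpha \wedge (1-\alpha )$ if $\alpha <1$, and
$\beta _{\ast }=2-\alpha $ if $\alpha \geq 1$. We always assume that
\begin{equation*}
0<\beta <\beta _{\ast },\qquad \gamma =\alpha +\beta .
\end{equation*}
Then $\beta <\alpha \wedge 1$ and $\gamma <2\wedge 2\alpha $. Also, $\gamma <1$
if $\alpha <1$, and $\gamma >1$ otherwise. Let $|f|_{0}=\sup |f|$, and for
$0<\kappa <\alpha \wedge 1$ let
\begin{equation*}
[f]_{\kappa }=\sup_{h\neq 0}\frac{|\delta _{h}f|_{0}}{\Vert h\Vert ^{\kappa }}
,\qquad |f|_{\kappa }=|f|_{0}+[f]_{\kappa }.
\end{equation*}
For the order $\gamma $ we use the Taylor polynomial
\begin{equation*}
T_{z}u(h)=u(z)+s\,\partial _{t}u(z)+1_{\alpha \geq 1}(\nabla u(z),y)
\end{equation*}
and put
\begin{equation*}
[u]_{\gamma }=\sup_{z,\,h\neq 0}\frac{|u(z+h)-T_{z}u(h)|}{\Vert h\Vert
^{\gamma }},\qquad |u|_{\gamma }=|u|_{0}+[u]_{\gamma }.
\end{equation*}
The spaces with the norms $|\cdot |_{\beta }$ and $|\cdot |_{\gamma }$ are
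denoted $C^{\beta }$ and $C^{\gamma }$. Comparing the Taylor polynomials at $z$
and $z^{\prime }$ on the set $z+Q_{\Vert z-z^{\prime }\Vert }$, we get
\begin{equation}
[\partial _{t}u]_{\beta }+1_{\alpha \geq 1}[\nabla u]_{\gamma -1}\leq
C[u]_{\gamma }.  \label{der}
\end{equation}
Hence $|u|_{\gamma }$ is equivalent to the usual parabolic norm
$|u|_{0}+|\partial _{t}u|_{\beta }+\sup_{t}[u(t,\cdot )]_{\gamma }$. The latter
norm defines $C^{\gamma }(J\times \R^{d})$ for an interval $J$. We recall the
interpolation inequality: for $0<\beta ^{\prime }<\beta $ and $\eps>0$,
\begin{equation}
|u|_{\beta }+1_{\alpha >1}|\nabla u|_{\beta }+|u|_{\alpha +\beta ^{\prime
}}\leq \eps[u]_{\gamma }+C_{\eps}|u|_{0}.  \label{interp}
\end{equation}

Fix $0<\eta \leq K$. For an operator (\ref{op}) and $r>0$, let
\begin{equation*}
b_{r}=1_{\alpha =1}b+\int \left( 1_{|y|\leq r}-\chi _{\alpha }(y)\right)
y\,\nu (dy).
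\end{equation*}
This is the drift of $A$ when $\chi _{\alpha }$ is replaced by
$1_{|y|\leq r}$.

\begin{definition}
The class $\cL=\cL(\eta ,K)$ consists of the operators \emph{(\ref{op})} that
satisfy \emph{(\ref{ell})} and, if $\alpha =1$, also
$\sup_{r}|b_{r}|\leq K$. The class $\cL^{+}=\cL^{+}(\eta ,K)$ consists of those
$A\in \cL$ for which
\begin{equation}
\nu \left( (y,e)>r\right) \geq \eta r^{-\alpha },\qquad r>0,\ |e|=1.
\label{half}
\end{equation}
The letter $\cK$ stands for either of these two classes.
\end{definition}

Let $L^{\theta }u(z)=A_{z}^{\theta }u(z)+B^{\theta }u(z)$. Here
$A_{z}^{\theta }$ is, for fixed $\theta $ and $z$, an operator of the form
(\ref{op}), and
\begin{equation*}
B^{\theta }u(z)=1_{\alpha >1}(l^{\theta }(z),\nabla u(z))-c^{\theta
}(z)u(z).
\end{equation*}

\noindent \textbf{Assumption A.} (i) $A_{z}^{\theta }\in \cK$ for all $\theta $
and $z$.

(ii) There are $K_{1}\geq 0$ and $\beta ^{\prime }\in (0,\beta )$ such that for
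all $\theta ,z,z^{\prime }$ and all
$\varphi \in C^{\alpha +\beta ^{\prime }}(\R^{d})$,
\begin{equation*}
|A_{z}^{\theta }\varphi (0)-A_{z^{\prime }}^{\theta }\varphi (0)|\leq
K_{1}\Vert z-z^{\prime }\Vert ^{\beta }|\varphi |_{\alpha +\beta ^{\prime }}.
\end{equation*}

\noindent \textbf{Assumption B.} $|l^{\theta }|_{\beta }+|c^{\theta }|_{\beta
}\leq K_{1}$ for all $\theta $, and
$F=\sup_{\theta }|f^{\theta }|_{\beta }<\infty $.

\begin{remark}
\rm
(a) With $N_{0}=(2K/\eta )^{1/\alpha }$, condition (\ref{ell}) gives
\begin{equation}
\nu \left( |(y,e)|>r,\ |y|\leq N_{0}r\right) \geq \tfrac{1}{2}\eta
r^{-\alpha }.  \label{ring}
\end{equation}
Hence $\int_{|y|\leq R}(y,e)^{2}\nu (dy)\geq cR^{2-\alpha }$. Conversely, this
integral is at most $\int (|y|\wedge r)^{2}\nu (dy)+R^{2}\nu (|(y,e)|>r)$.
Taking $R/r$ large, we see that, given the upper bound, the lower bound in
(\ref{ell}) is equivalent to the usual nondegeneracy of second moments. A
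symmetric operator in $\cL(\eta ,K)$ belongs to $\cL^{+}(\eta /2,K)$.

(b) The kernels of \cite{MP14} satisfy (\ref{ell}). Indeed, they are bounded,
and $m\geq m_{0}$ with $m_{0}$ homogeneous of degree zero, so that
\begin{equation*}
\nu (|(y,e)|>r)\geq \frac{r^{-\alpha }}{\alpha }\int_{S^{d-1}}|(w,e)|^{\alpha
}m_{0}(w)\,dw.
\end{equation*}
The last integral is assumed there to be bounded from below.

(c) Assumption A(ii) holds if
$\nu _{z}^{\theta }(dy)=m^{\theta }(z,y)\pi ^{\theta }(dy)$, where
$\pi ^{\theta }$ satisfies the upper bound in (\ref{ell}), and $m^{\theta }$
and $b^{\theta }$ are uniformly $\beta $-H\"{o}lder in $z$. It also holds if
$\nu _{z}^{\theta }$ is the image of a fixed stable L\'{e}vy measure (symmetric
if $\alpha =1$) under bounded invertible matrices $G^{\theta }(z)$ that are
uniformly H\"{o}lder of an order greater than $\beta /(\alpha \wedge 1)$. In
this case the directions of the jumps depend on the point.
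\end{remark}

Our principal result concerns the Cauchy problem.

\begin{theorem}
\label{main}There is $\beta _{0}=\beta _{0}(\alpha ,d,\eta /K)\in (0,\beta
_{\ast }]$ with the following property. Let $\beta <\beta _{0}$, let
Assumptions \textbf{A} and \textbf{B} hold on $E$, and let
$g\in C^{\alpha +\beta }(\R^{d})$. Then \emph{(\ref{bell})} has a unique
solution $u\in C^{\alpha +\beta }(E)$, and
\begin{equation*}
|\partial _{t}u|_{\beta }+\sup_{t}|u(t,\cdot )|_{\alpha +\beta }\leq N\left(
F+|g|_{\alpha +\beta }\right)
\end{equation*}
with $N=N(\alpha ,\beta ,\beta ^{\prime },d,\eta ,K,K_{1},T)$. One can take

\emph{(i)} $\beta _{0}=\alpha \wedge (1-\alpha )$ if $\alpha <1$;

\emph{(ii)} $\beta _{0}=c(\alpha )\eta /K$ if $\alpha \geq 1$ and
$\cK=\cL^{+}$.
\end{theorem}

We derive it from a statement in the whole space, which covers elliptic
equations as well. The number $\beta _{0}$ is the same in all the theorems.

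\begin{theorem}
\label{whole}Let $\beta <\beta _{0}$, let Assumptions \textbf{A} and
\textbf{B} hold on $\R^{d+1}$, and let $c^{\theta }\geq \lambda >0$. Then the
equation
\begin{equation}
\partial _{t}u=\sup_{\theta }\left[ L^{\theta }u+f^{\theta }\right]
\label{eqw}
\end{equation}
has a unique solution $u\in C^{\alpha +\beta }(\R^{d+1})$, and
$|u|_{\alpha +\beta }\leq NF$ with
$N=N(\alpha ,\beta ,\beta ^{\prime },d,\eta ,K,K_{1},\lambda )$. If the data do
not depend on $t$, neither does $u$.
\end{theorem}

For the interior estimate, let $A^{\theta }\in \cK$ have constant coefficients,
let $f^{\theta }\in C^{\beta }(\R^{d})$, and put
$\cI\varphi =\sup_{\theta }[A^{\theta }\varphi +f^{\theta }]$. A bounded
continuous function $u$ on $\R^{d}$ is a viscosity solution of $\cI u=0$ in
$\B_{1}$ if, for every $\varphi \in C_{b}^{2}(\R^{d})$, we have
$\cI\varphi (x)\geq 0$ at each global maximum point $x\in \B_{1}$ of
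$u-\varphi $, and $\cI\varphi (x)\leq 0$ at each global minimum point
$x\in \B_{1}$.

\begin{theorem}
\label{interior}Let $\beta <\beta _{0}$, and let $u\in C^{\beta }(\R^{d})$ be a
viscosity solution of $\cI u=0$ in $\B_{1}$. Then
\begin{equation*}
|u|_{C^{\alpha +\beta }(\B_{1/2})}\leq N\Big(|u|_{\beta }+\sup_{\theta
}|f^{\theta }|_{\beta }\Big),\qquad N=N(\alpha ,\beta ,d,\eta ,K).
\end{equation*}
\end{theorem}

The global norm $|u|_{\beta }$ cannot be replaced by $|u|_{0}$, even under
(\ref{comp}) (see \cite{Se}).

\section{Auxiliary results}

All operators in this section have constant coefficients. For $A\in \cK$ we
write $\cA=A-\partial _{t}$.

\subsection{Operators with constant coefficients}

The upper bound in (\ref{ell}) implies, for $0\leq p<\alpha <q$,
\begin{equation}
\int_{|y|>r}|y|^{p}\nu (dy)\leq CKr^{p-\alpha },\quad \int_{|y|\leq
r}|y|^{q}\nu (dy)\leq CKr^{q-\alpha },\quad |b_{r}|\leq CKr^{1-\alpha },
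\label{mom}
\end{equation}
where $C$ depends only on $\alpha ,p,q$. (For $\alpha =1$ the last bound is an
assumption.) The class $\cK$ is convex. It is also invariant under dilations:
the operator $\varphi \mapsto r^{\alpha }\big(A[\varphi (\cdot /r)]\big)(r\,\cdot )$
has the L\'{e}vy measure $r^{\alpha }\nu (r\,\cdot )$ and belongs to $\cK$.

\begin{lemma}
\label{compact}Let $0\leq p<\alpha $, and let $\Phi $ be the set of functions
$\varphi $ on $\R^{d}$ with $[\varphi ]_{\gamma }\leq 1$ and
$|\varphi (x)|\leq (1+|x|)^{p}$. Then $|A\varphi (0)|\leq C$ for $A\in \cK$ and
$\varphi \in \Phi $.

Every sequence in $\cK$ has a subsequence $A_{k}$ that converges to some
$A\in \cK$ in the following sense: $\nu _{k}\rightarrow \nu $ vaguely on
$\R^{d}\setminus \{0\}$, and $A_{k}\varphi _{k}(0)\rightarrow A\varphi (0)$
whenever $\varphi _{k}\in \Phi $ and $\varphi _{k}\rightarrow \varphi $ locally
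uniformly.
\end{lemma}

\begin{proof}
The bound follows from (\ref{mom}). Choose a vaguely convergent subsequence. The
measures have uniformly small tails, so (\ref{ell}) and (\ref{half}) pass to the
limit.

If $\alpha =1$, fix $r_{0}$ with $\nu (|y|=r_{0})=0$, take a further subsequence
along which $b_{k,r_{0}}$ converges, and define $b$ so that $b_{r_{0}}$ is the
limit. Then $b_{k,r}\rightarrow b_{r}$ for all but countably many $r$. Since
$b_{r}$ is right continuous in $r$, we have $|b_{r}|\leq K$ for all $r$. In this
case we write the operators with the cutoff $1_{|y|\leq r_{0}}$.

By (\ref{mom}), the regions $|y|\leq \eps$ and $|y|\geq 1/\eps$ contribute to
$A_{k}\varphi _{k}(0)$ an amount that tends to zero with $\eps$, uniformly in
$k$. On the remaining region we use vague convergence, together with
$\nabla \varphi _{k}(0)\rightarrow \nabla \varphi (0)$ if $\alpha \geq 1$.
\end{proof}

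A function with $[u]_{\gamma }<\infty $ may grow too fast for $Au$ to exist, but
its increments do not. Indeed, if $T_{0}u=0$, then by (\ref{der})
\begin{equation}
|\delta _{h}u(z)|\leq C[u]_{\gamma }(1+\Vert h\Vert )^{\gamma }(1+\Vert
z\Vert )^{p},\qquad p=\beta \vee (\gamma -1)<\alpha .  \label{growth}
\end{equation}
So $\cA\delta _{h}u$ is well defined. It does not change when a Taylor
polynomial is subtracted from $u$. By translation, dilation and Lemma
\ref{compact},
\begin{equation}
|\cA\delta _{h}u(z)|\leq C[u]_{\gamma }\Vert h\Vert ^{\beta }.  \label{hold}
\end{equation}
Also,
\begin{equation}
\cA\delta _{h}u(z)=\cA\delta _{z+h}u(0)-\cA\delta _{z}u(0).  \label{cocycle}
\end{equation}
In particular, $h\mapsto \cA\delta _{h}u(0)$ is continuous.

\begin{lemma}
\label{linear}Let $[u]_{\gamma }<\infty $ and $A\in \cK$. If
$\cA\delta _{h}u(0)=0$ for all $h\in \R^{d+1}$, then $u$ is affine.
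\end{lemma}

\begin{proof}
Fix $h$. The function $v=\delta _{h}u+\delta _{-h}u$ is bounded, and $\cA v=0$
by (\ref{cocycle}). Let $Z$ be the L\'{e}vy process generated by $A$. It\^{o}'s
formula, applied to mollifications of $v$, gives
\begin{equation*}
v(t,x)=\mathbf{E}\,v(t-\tau ,x+Z_{\tau }),\qquad \tau >0.
\end{equation*}
By (\ref{mom}) and (\ref{ring}), the symbol $\psi $ of $A$ satisfies
$|\psi (\xi )|\leq C|\xi |^{\alpha }$ and
$\operatorname{Re}\psi (\xi )\leq -c|\xi |^{\alpha }$. Therefore the laws of
$\tau ^{-1/\alpha }Z_{\tau }$, $\tau >0$, are tight and have uniformly Lipschitz
densities. It follows that the total variation distance between the laws of
$x+Z_{\tau }$ and $Z_{\tau }$ tends to zero as $\tau \rightarrow \infty $. So
$v$ does not depend on $x$, and by the equation it is a constant.

Then $u(nh)=\frac{1}{2}n^{2}v+O(n)$. Since $\gamma <2\wedge 2\alpha $, we also
have $u(nh)=o(n^{2})$. Hence $v=0$ for every $h$, and $u$ is affine.
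\end{proof}

\subsection{Convexity of entire solutions}

\begin{definition}
Let $M\geq 0$. A function $u$ on $\R^{d+1}$ has property $P(M)$ if
$[u]_{\gamma }<\infty $ and for every $z$ there is $A\in \cK$ such that
\begin{equation}
\cA\delta _{h}u(z)\leq M\Vert h\Vert ^{\beta }\quad \text{for all }h\in
\R^{d+1}.  \label{P}
\end{equation}
Such an $A$ is called optimal for $u$ at $z$.
\end{definition}

Property $P(M)$ and the seminorm $[u]_{\gamma }$ are preserved by translations,
by subtraction of a Taylor polynomial, and by the dilations
$u\mapsto r^{-\gamma }u(r^{\alpha }t,rx)$.

\begin{lemma}
\label{stable}Let $u_{k}$ have property $P(M_{k})$, where
$M_{k}\rightarrow 0$, $[u_{k}]_{\gamma }\leq 1$ and $T_{0}u_{k}=0$. Then a
subsequence converges locally uniformly to a function with property $P(0)$.
\end{lemma}

\begin{proof}
By (\ref{der}) and the Arzel\`{a}--Ascoli theorem, a subsequence converges to
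some $u$, together with the derivatives that enter $T_{z}$. So
$[u]_{\gamma }\leq 1$. Fix $z$, and let $A_{k}$ be optimal for $u_{k}$ at $z$.
By (\ref{growth}) and Lemma \ref{compact}, a limit point of $A_{k}$ satisfies
(\ref{P}) for $u$ with $M=0$.
\end{proof}

The next lemma takes the place of the Krylov--Safonov theory.

\begin{lemma}
\label{convex}A function with property $P(0)$ is convex on $\R^{d+1}$.
\end{lemma}

\begin{proof}
We may assume that $[u]_{\gamma }\leq 1$. Let $\mu $ be a probability measure on
$\R^{d+1}$ that is invariant under $h\mapsto -h$, has finite moments of all
orders, and has full support. Put
\begin{equation*}
v(z)=\int \delta _{h}u(z)\,\mu (dh)=\int \left[ u(z+h)-T_{z}u(h)\right] \mu
(dh).
\end{equation*}
This function is bounded. Let $m=\inf v$, and choose $z_{k}$ with
$v(z_{k})\rightarrow m$. By Lemma \ref{stable}, a subsequence of
$u(z_{k}+\cdot )-T_{z_{k}}u$ converges to a function $\bar{u}$ with property
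$P(0)$. By dominated convergence, $\bar{v}=\int \delta _{h}\bar{u}\,\mu (dh)$ is
the pointwise limit of $v(z_{k}+\cdot )$. Hence
$\bar{v}\geq m=\bar{v}(0)$.

Let $A$ be optimal for $\bar{u}$ at $0$. The function $\bar{v}\in C^{\gamma }$
has a global minimum at $0$, so $\cA\bar{v}(0)\geq 0$. On the other hand, by
(\ref{growth}) and Fubini's theorem,
\begin{equation*}
\cA\bar{v}(0)=\int \cA\delta _{h}\bar{u}(0)\,\mu (dh),
\end{equation*}
and the integrand is continuous and nonpositive. As $\mu $ has full support, the
integrand vanishes identically. By Lemma \ref{linear}, $\bar{u}$ is affine.
Therefore $m=\bar{v}(0)=0$, that is, $v\geq 0$.

Now fix $h$. Let $\mu $ be the sum of $\eps$ times the standard Gaussian measure
and the masses $(1-\eps)/2$ at $h$ and $-h$. Letting $\eps\rightarrow 0$, we get
$\delta _{h}u+\delta _{-h}u\geq 0$. Since $u$ is continuous, it is convex.
\end{proof}

\subsection{A Liouville theorem}

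\begin{proposition}
\label{liouville}There is $\beta _{0}=\beta _{0}(\alpha ,d,\eta /K)>0$ such
that for $\beta <\beta _{0}$ every function with property $P(0)$ is affine. It
can be chosen as in parts \emph{(i)} and \emph{(ii)} of Theorem \ref{main}.
\end{proposition}

The case $\alpha \geq 1$ requires three lemmas. In them we assume that
$\alpha \geq 1$ and $\beta <1/2$. We call $u$ \emph{normalized} if it has
property $P(0)$ and $T_{0}u=0$. By Lemma \ref{convex}, such a function is convex
and $u\geq 0=u(0)$. Let $\omega (r)=\sup_{Q_{r}}u$ and
\begin{eqnarray*}
a(r) &=&r^{-\alpha }\omega (r),\qquad \qquad \qquad \bar{a}(r)=\sum_{j\geq
0}2^{-3j/4}a(2^{j}r), \\
a_{1}(r) &=&r^{-\alpha }\sup_{|y|\leq r}u(0,y),\qquad a_{2}(r)=r^{-\alpha
}\max_{\pm }u(\pm r^{\alpha },0).
\end{eqnarray*}
All four functions are $O(r^{\beta })$, and
$a_{1},a_{2}\leq a\leq \bar{a}$. Convexity gives
\begin{equation}
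|\nabla u|\leq \frac{\omega (2r)}{r},\qquad |\partial _{t}u|\leq \frac{\omega
(2r)}{r^{\alpha }}\qquad \text{on }Q_{r}.  \label{lip}
\end{equation}
Since $2u(t,x)\leq u(2t,0)+u(0,2x)$, it also gives
\begin{equation}
a(r)\leq 2a_{1}(2r)+2a_{2}(2r).  \label{split}
\end{equation}

\begin{lemma}
\label{two}There is $C_{0}=C_{0}(\alpha )\geq 1$ with the following property.
For every normalized $u$ and every $R>0$,
\begin{equation}
a_{2}(R)\leq a_{1}(R)+C_{0}K\bar{a}(R),  \label{time}
\end{equation}
and there is $A\in \cK$, depending on $u$ and $R$, whose L\'{e}vy measure
satisfies
\begin{equation}
\int_{|y|\leq R}u(0,y)\,\nu (dy)\leq a_{1}(R)+C_{0}K\bar{a}(R).  \label{space}
\end{equation}
\end{lemma}

\begin{proof}
Let $D(z,y)=u(z+y)-u(z)-(\nabla u(z),y)\geq 0$. The function
\begin{equation*}
x\mapsto u(2R^{\alpha },x)-\omega (2R)|x|^{2}/R^{2},\qquad |x|\leq 2R,
\end{equation*}
is nonnegative at $0$ and nonpositive for $|x|\geq R$. So it has a maximum point
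$x$ with $|x|\leq R$. At $z=(2R^{\alpha },x)$ we then have
\begin{equation}
D(z,y)\leq \omega (2R)|y|^{2}/R^{2},\qquad |y|\leq R.  \label{touch}
\end{equation}

Let $A$ be optimal for $u$ at $z$. Let $z^{\prime }$ be one of the points $0$
and $(-R^{\alpha },0)$, and put $\varphi (y)=u(z^{\prime }+y)-u(z+y)$.
Inequality (\ref{P}) with $h=z^{\prime }-z$ reads
\begin{eqnarray*}
&&\int_{|y|\leq R}D(z^{\prime },y)\nu (dy)+\partial _{t}u(z)-\partial
_{t}u(z^{\prime }) \\
&\leq &\int_{|y|\leq R}D(z,y)\nu (dy)-\int_{|y|>R}[\varphi (y)-\varphi
(0)]\nu (dy)-(b_{R},\nabla \varphi (0)).
\end{eqnarray*}
By (\ref{lip}), $|\nabla \varphi (0)|\leq \omega (4R)/R$ and
\begin{equation*}
|\varphi (y)|\leq 2^{1-j}\omega (2^{j+2}R)\qquad \text{for }|y|\leq 2^{j}R,\
j\geq 1.
\end{equation*}
Using (\ref{mom}) and (\ref{touch}), and summing over dyadic annuli, we obtain
\begin{equation}
\int_{|y|\leq R}D(z^{\prime },y)\nu (dy)+\partial _{t}u(z)-\partial
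_{t}u(z^{\prime })\leq C_{0}K\bar{a}(R).  \label{basic}
\end{equation}

By convexity, $2R^{\alpha }\partial _{t}u(z)\geq u(z)-u(0,x)$ and
$u(z)\geq 2u(R^{\alpha },0)-u(0,-x)$. Hence
\begin{equation*}
\partial _{t}u(z)\geq R^{-\alpha }u(R^{\alpha },0)-a_{1}(R).
\end{equation*}
For $z^{\prime }=0$ we have $\partial _{t}u(z^{\prime })=0$ and
$D(z^{\prime },y)=u(0,y)$, so (\ref{basic}) gives (\ref{space}). For
$z^{\prime }=(-R^{\alpha },0)$ we have
$-\partial _{t}u(z^{\prime })\geq R^{-\alpha }u(-R^{\alpha },0)$, so
(\ref{basic}) gives (\ref{time}).
\end{proof}

The next two lemmas are needed only when (\ref{half}) is not assumed. They
exclude the possibility that $u(0,\cdot )$ is small just where $\nu $ has its
mass.

\begin{lemma}
\label{barrier}Let $\rho >0$ and $q(x)=(\rho ^{2}-|x|^{2})/(1+|x|^{2})$, and let
$\xi :\R\rightarrow \R^{d}$ be affine. If $N$ is large enough, the function
\begin{equation*}
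\Psi (t,x)=e^{-Nt}\left[ q(x-\xi (t))_{+}\right] ^{2}
\end{equation*}
satisfies $\cA\Psi \geq \Psi $ on $\{\Psi >0\}$ for all $A\in \cL$.
\end{lemma}

\begin{proof}
Consider a point at which $q=q(x-\xi (t))>0$, and let
$\Delta =q(x-\xi (t)+y)-q$. We have
\begin{equation*}
(q+\Delta )_{+}^{2}-q^{2}-2q\Delta \geq q\,(|\Delta |-q)_{+}.
\end{equation*}
Since $Aq$ and $\nabla q$ are bounded,
\begin{equation*}
e^{Nt}\cA\Psi \geq Nq^{2}-C_{1}q+q\int_{|y|\leq 1}(|\Delta |-q)_{+}\,\nu
(dy).
\end{equation*}
For small $q>0$ the gradient of $q$ is bounded away from zero, so
$|\Delta |\geq c|(y,e)|-C|y|^{2}$ with some unit vector $e$. By (\ref{ell}) and
(\ref{mom}), the last integral is at least
\begin{equation*}
c\int_{q/c}^{1}(\eta r^{-\alpha }-K)\,dr-C.
\end{equation*}
As $\alpha \geq 1$, this exceeds $C_{1}$ for all $q\leq q_{0}$, where $q_{0}>0$
does not depend on $A$. It remains to take $N=1+C_{1}/q_{0}$.
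\end{proof}

\begin{lemma}
\label{charge}For every $\eps>0$ there is $N=N(\eps,\alpha ,d,\eta ,K)>1$, not
depending on $\beta $, such that for all normalized $u$, all $A\in \cL$ and all
$r>0$,
\begin{equation*}
a_{1}(r)\leq \eps\,\bar{a}(r)+N\int_{r<|y|\leq Nr}u(0,y)\,\nu (dy).
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that the inequality fails with $N=k$ for some $u_{k},\nu _{k},r_{k}$ and
exponents $\beta _{k}$. After a dilation and a multiplication by a constant, we
may assume that $r_{k}=1$ and that $\bar{a}(1)=1$ for $u_{k}$. Then
\begin{equation*}
\sup_{|y|\leq 1}u_{k}(0,y)\geq \eps,\qquad \int_{1<|y|\leq k}u_{k}(0,y)\,\nu
_{k}(dy)\leq \frac{1}{k}.
\end{equation*}
Moreover, $u_{k}(z)\leq C(1+\Vert z\Vert )^{\alpha +3/4}$, and by (\ref{lip}),
\begin{equation}
|\nabla u_{k}(z)|\leq C(1+\Vert z\Vert )^{\alpha -1/4}.  \label{gradk}
\end{equation}
Along a subsequence, $u_{k}$ converges locally uniformly to a convex function
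$u\geq 0$, and $\nu _{k}$ converges vaguely to a measure $\nu $ that satisfies
(\ref{ell}). The function $u(0,\cdot )$ is not identically zero. Its zero set is
closed and convex, and contains $0$ and
$\operatorname{supp}\nu \cap \{|y|>1\}$.

Let $S$ be the set of unit vectors $e$ such that $u(0,re)=0$ for all $r\geq 0$.
Letting $r\rightarrow \infty $ in (\ref{ring}), we find, for each unit vector
$e_{0}$, some $e\in S$ with $|(e,e_{0})|\geq 1/N_{0}$. So $S$ spans $\R^{d}$.

Fix $e\in S$, and put $w=\delta _{-e}u$ and $w_{k}=\delta _{-e}u_{k}$. A convex
function that is bounded on a ray is nonincreasing in the direction of that ray
on every parallel line. Hence $w\geq 0$ on $\R^{d+1}$, and $w(0,e)=0$. We claim
that
\begin{equation}
w(0,\cdot )=0.  \label{claim}
\end{equation}
Given (\ref{claim}), the convex function $u(0,\cdot )$ is periodic, and thus
constant, in every direction $e\in S$. Then it vanishes identically, which is a
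contradiction.

To prove (\ref{claim}), suppose that $w(0,x_{1})>0$. For some small
$\tau ,\rho >0$, the function $w(-\tau ,\cdot )$ has a positive lower bound on
$x_{1}+\B_{\rho }$. Take $\Psi $ from Lemma \ref{barrier} with
$\xi (-\tau )=x_{1}$ and $\xi (0)=e$. Multiply it by a small constant, so that
$\Psi \leq w$ at $t=-\tau $, and let $m=\Psi (0,e)>0$.

Choose $R_{k}\rightarrow \infty $ so slowly that $w_{k}-w\rightarrow 0$
uniformly on $[-\tau ,0]\times \bar{\B}_{R_{k}}$. Let $z_{k}=(t_{k},x_{k})$
maximize $\Psi -w_{k}$ on this set. The maximum is at least $m-o(1)$. Hence
$\Psi (z_{k})\geq m-o(1)$, and for large $k$ the points $x_{k}$ stay bounded and
$t_{k}>-\tau $. At $z_{k}$ we have $\partial _{t}(\Psi -w_{k})\geq 0$ and
$\nabla (\Psi -w_{k})=0$. So, by (\ref{gradk}) and (\ref{mom}),
\begin{equation*}
\cA(\Psi -w_{k})(z_{k})\leq CR_{k}^{-1/4}\qquad \text{for all }A\in \cL.
\end{equation*}
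If $A$ is optimal for $u_{k}$ at $z_{k}$, then $\cA w_{k}(z_{k})\leq 0$.
Therefore
\begin{equation*}
m-o(1)\leq \Psi (z_{k})\leq \cA\Psi (z_{k})\leq CR_{k}^{-1/4}.
\end{equation*}
This is impossible for large $k$, and (\ref{claim}) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
Let $u$ have property $P(0)$. It is convex by Lemma \ref{convex}.

\emph{The case }$\alpha <1$. Since $\gamma <1$, the convex function
$u(t,\cdot )$ grows sublinearly, so it is constant. Then (\ref{P}) says that
$\partial _{t}u(t+s)\geq \partial _{t}u(t)$ for all real $s$ and $t$. Hence $u$
is affine, and we can take $\beta _{0}=\beta _{\ast }$.

\emph{The case }$\alpha \geq 1$. Replacing $u(t,x)$ by $u(\kappa t,x)$ replaces
$(\eta ,K)$ by $(\kappa \eta ,\kappa K)$. So we may assume that
$K=1/(40C_{0})$, with the ratio $\eta /K$ unchanged, and that $u$ is normalized.
For $\beta <\sigma \leq 1/2$ and a function $\phi \geq 0$, put
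\begin{equation*}
I[\phi ]=\int_{1}^{\infty }\phi (r)\frac{dr}{r^{1+\sigma }}.
\end{equation*}
Then $I[\bar{a}]<\infty $ and
\begin{equation}
I[\phi (N\cdot )]\leq N^{1/2}I[\phi ]\quad (N\geq 1),\qquad I\left[ R\mapsto
\int_{1}^{R}\phi (r)\frac{dr}{r}\right] =\frac{1}{\sigma }I[\phi ].
\label{I}
\end{equation}
By (\ref{I}), (\ref{split}) and (\ref{time}),
\begin{equation*}
I[\bar{a}]\leq 7I[a]\leq 20\left( I[a_{1}]+I[a_{2}]\right) \leq
40I[a_{1}]+\tfrac{1}{2}I[\bar{a}].
\end{equation*}
Thus
\begin{equation}
I[\bar{a}]\leq 80\,I[a_{1}].  \label{80}
\end{equation}
It suffices to find $\sigma \in (0,1/2]$, not depending on $u$ and $\beta $, for
which $I[a_{1}]=0$. Then $u=0$ by (\ref{80}), and
$\beta _{0}=\sigma \wedge \beta _{\ast }$ has the required property.

Assume first that $\cK=\cL^{+}$. Let $X(r)=r^{\alpha }a_{1}(r)$, and let $\nu $
be the measure in (\ref{space}). If $X(r)>s>0$, the closed convex set
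$\{u(0,\cdot )\leq s\}$ misses a point of $\bar{\B}_{r}$. So it is disjoint from
some half-space $\{(y,e)>r\}$. By (\ref{half}),
\begin{equation*}
\nu \left( u(0,\cdot )>s\right) \geq \eta \sup \{r^{-\alpha }:X(r)>s\}=\eta
\alpha \int_{0}^{\infty }1_{X(r)>s}\frac{dr}{r^{1+\alpha }}.
\end{equation*}
We integrate over $0<s<X(R)$ and use (\ref{space}) and (\ref{ell}):
\begin{equation*}
\eta \int_{0}^{R}a_{1}(r)\frac{dr}{r}\leq \int \left[ u(0,y)\wedge X(R)\right]
\nu (dy)\leq (1+K)a_{1}(R)+C_{0}K\bar{a}(R)\leq 3\bar{a}(R).
\end{equation*}
By (\ref{I}) and (\ref{80}), $\eta \,I[a_{1}]\leq 240\,\sigma I[a_{1}]$. So
$\sigma =\eta /300$ will do. In terms of the original constants this is
$\eta /(12000\,C_{0}K)$, which gives part (ii) of Theorem \ref{main}.

Now let $\cK=\cL$. Take $N$ from Lemma \ref{charge} with $\eps=1/200$. Given
$R>1$, let $\nu $ be the measure in (\ref{space}) for the radius $NR$. We apply
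Lemma \ref{charge} to this one measure for all $r\in (1,R)$ and integrate:
\begin{eqnarray*}
\int_{1}^{R}a_{1}(r)\frac{dr}{r} &\leq &\eps\int_{1}^{R}\bar{a}(r)\frac{dr}{r}
+N\log N\int_{|y|\leq NR}u(0,y)\,\nu (dy) \\
&\leq &\eps\int_{1}^{R}\bar{a}(r)\frac{dr}{r}+2(N\log N)\,\bar{a}(NR).
\end{eqnarray*}
By (\ref{I}) and (\ref{80}),
\begin{equation*}
I[a_{1}]\leq 80\left( \eps+2\sigma N^{3/2}\log N\right) I[a_{1}].
\end{equation*}
The factor on the right is less than one for small $\sigma $, and then
$I[a_{1}]=0$.
\end{proof}

\section{Proofs of the main theorems}

From now on $\beta _{0}$ is the number from Proposition \ref{liouville}. We
begin with the a priori estimates.

\begin{proposition}
\label{key}Let $\beta <\beta _{0}$. There is $C=C(\alpha ,\beta ,d,\eta ,K)$
such that $[u]_{\gamma }\leq CM$ for every $u$ with property $P(M)$.
\end{proposition}

\begin{proof}
Otherwise there are functions $u_{k}$ with $[u_{k}]_{\gamma }=1$ and with
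property $P(1/k)$. After a translation, a dilation and the subtraction of a
Taylor polynomial, we may assume that $T_{0}u_{k}=0$ and
$|u_{k}(h_{k})|\geq 1/2$ for some $h_{k}$ with $\Vert h_{k}\Vert =1$. By Lemma
\ref{stable}, a subsequence converges to a function $u\neq 0$ with property
$P(0)$, and $|u(z)|\leq \Vert z\Vert ^{\gamma }$. By Proposition
\ref{liouville}, $u$ is affine. But $\gamma \notin \{1,\alpha \}$, so the only
affine function with this bound is zero.
\end{proof}

\begin{corollary}
\label{apriori}Let $\beta <\beta _{0}$, let Assumption \textbf{A} hold on
$\R^{d+1}$, and let $u\in C^{\gamma }$ satisfy
$\partial _{t}u(z)=\sup_{\theta }[A_{z}^{\theta }u(z)+g^{\theta }(z)]$ for all
$z$. Then
\begin{equation*}
[u]_{\gamma }\leq C\Big(\sup_{\theta }[g^{\theta }]_{\beta }+K_{1}|u|_{\alpha
+\beta ^{\prime }}\Big).
\end{equation*}
If the operators $A_{z}^{\theta }$ do not depend on $z$, the last term is
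absent.
\end{corollary}

\begin{proof}
Denote the expression in parentheses by $M$. Fix $z$, and choose $\theta _{k}$
that attains the supremum at $z$ up to $1/k$. At any other point
$z^{\prime }=z+h$ we have
$(A_{z^{\prime }}^{\theta _{k}}-\partial _{t})u(z^{\prime })+g^{\theta
_{k}}(z^{\prime })\leq 0$. Subtracting and using Assumption A(ii), we get
\begin{equation*}
(A_{z}^{\theta _{k}}-\partial _{t})\delta _{h}u(z)\leq M\Vert h\Vert ^{\beta
}+1/k.
\end{equation*}
By Lemma \ref{compact}, $u$ has property $P(M)$, and Proposition \ref{key}
applies.
\end{proof}

\begin{lemma}
\label{max}Let $0<\beta <\beta _{\ast }$, let Assumption \textbf{A}\emph{(i)}
hold, let $l^{\theta }$ and $c^{\theta }$ be uniformly bounded, and let
$c^{\theta }\geq \lambda >0$. Let $J$ be $\R$, $(-\infty ,0]$ or $[0,T]$.
Suppose that $u,\tilde{u}\in C^{\gamma }(J\times \R^{d})$ solve
\emph{(\ref{eqw})} with the free terms $f^{\theta }$ and $\tilde{f}^{\theta }$,
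and that $u(0,\cdot )=\tilde{u}(0,\cdot )$ if $J=[0,T]$. Then
\begin{equation*}
\lambda |u-\tilde{u}|_{0}\leq \sup_{\theta }|f^{\theta }-\tilde{f}^{\theta
}|_{0}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $w=u-\tilde{u}$, and suppose that $S=\sup w>0$. Fix
$\phi \in C_{0}^{\infty }(\R^{d+1})$ with $0\leq \phi \leq 1=\phi (0)$. For
$0<\eps<S$ choose $z_{0}$ with $w(z_{0})>S-\eps$. The function
$w+\eps\phi (\cdot -z_{0})$ attains its maximum at some point $z_{1}$, and
$w(z_{1})>S-\eps$. In particular, $z_{1}$ does not lie on the initial
hyperplane. Hence, for all $\theta $,
\begin{equation*}
(L^{\theta }-\partial _{t})w(z_{1})\leq C\eps-\lambda (S-\eps).
\end{equation*}
Subtracting the equations at $z_{1}$ and letting $\eps\rightarrow 0$, we get
$\lambda S\leq \sup_{\theta }|f^{\theta }-\tilde{f}^{\theta }|_{0}$. The same
argument applies to $-w$.
\end{proof}

\subsection{Proof of Theorem \protect\ref{whole}}

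Uniqueness follows from Lemma \ref{max}, and it implies the last assertion of
the theorem. If $u\in C^{\gamma }$ is a solution, the same lemma gives
$|u|_{0}\leq F/\lambda $. Corollary \ref{apriori} with
$g^{\theta }=B^{\theta }u+f^{\theta }$ and inequality (\ref{interp}) then give
\begin{equation}
|u|_{\gamma }\leq NF.  \label{est}
\end{equation}

For existence, fix $A_{0}\in \cK$ and put
\begin{equation*}
L_{\tau }^{\theta }=\tau L^{\theta }+(1-\tau )(A_{0}-\lambda ),\qquad 0\leq
\tau \leq 1.
\end{equation*}
Since $\cK$ is convex, (\ref{est}) holds for these operators with $N$
independent of $\tau $. Let us call $\tau $ \emph{good} if equation (\ref{eqw})
with the operators $L_{\tau }^{\theta }$ is solvable in $C^{\gamma }$ for every
family $(f^{\theta })$ bounded in $C^{\beta }$.

The value $\tau =0$ is good. Indeed, the equation is then linear, with the free
term $f=\sup_{\theta }f^{\theta }\in C^{\beta }$. If $f$ is smooth with bounded
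derivatives, a solution is
$\int_{0}^{\infty }e^{-\lambda s}\mathbf{E}f(t-s,x+Z_{s})\,ds$, where $Z$ is
generated by $A_{0}$. The general case follows by mollification, (\ref{est}) and
Lemma \ref{compact}.

Let $\tau _{0}$ be good. The set $\mathcal{B}=\{v:|v|_{\gamma }\leq 2NF\}$ is
convex and compact in the topology of locally uniform convergence. For
$v\in \mathcal{B}$, let $u=Sv$ be the solution of
\begin{equation*}
\partial _{t}u=\sup_{\theta }\left[ L_{\tau _{0}}^{\theta }u+f^{\theta
}+(L_{\tau }^{\theta }-L_{\tau _{0}}^{\theta })v\right] .
\end{equation*}
By (\ref{hold}) and Assumptions A and B,
\begin{equation*}
|(L_{\tau }^{\theta }-L_{\tau _{0}}^{\theta })v|_{\beta }\leq C_{2}|\tau -\tau
_{0}|\,|v|_{\gamma }.
\end{equation*}
So $S$ maps $\mathcal{B}$ into itself if $2NC_{2}|\tau -\tau _{0}|\leq 1$.

If $v_{k}\rightarrow v$ in $\mathcal{B}$, then at every point
$\partial _{t}v_{k}\rightarrow \partial _{t}v$, and
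$\sup_{\theta ,\tau }|L_{\tau }^{\theta }(v_{k}-v)|\rightarrow 0$ by Lemma
\ref{compact}. The same holds along any convergent subsequence of $Sv_{k}$.
Hence every limit point of $Sv_{k}$ solves the equation for $Sv$, and by
uniqueness $S$ is continuous. By the Schauder--Tychonoff theorem $S$ has a fixed
point, so $\tau $ is good. The admissible step does not depend on $\tau _{0}$,
and we reach $\tau =1$ in finitely many steps.

\subsection{Proof of Theorem \protect\ref{main}}

Replacing $u$ by $e^{-(K_{1}+1)t}(u-g)$, we may assume that $g=0$ and
$c^{\theta }\geq 1$. Uniqueness follows from Lemma \ref{max}.

Extend the coefficients and $f^{\theta }$ to $\R^{d+1}$ by replacing $t$ with
$(t\vee 0)\wedge T$. Let $H=\sup_{\theta }f^{\theta }(0,\cdot )$, and let
$H_{r}$ be its mollification at the scale $r$. Take
$\zeta \in C_{0}^{\infty }(\R)$ equal to $1$ near $0$, and put
\begin{equation*}
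v(t,x)=t\,\zeta (t)H_{|t|^{1/\alpha }}(x).
\end{equation*}
The bounds $|\partial _{r}^{i}\nabla ^{j}H_{r}|\leq CFr^{\beta -i-j}$,
$i+j\geq 1$, show that $|v|_{\gamma }\leq CF$. Also $v(0,\cdot )=0$ and
$\partial _{t}v(0,\cdot )=H$. Hence the function
\begin{equation*}
f_{0}=1_{t\leq 0}\Big(\partial _{t}v-\sup_{\theta }[L^{\theta }v+f^{\theta }]
\Big)
\end{equation*}
vanishes at $t=0$, and $|f_{0}|_{\beta }\leq CF$.

By Theorem \ref{whole}, equation (\ref{eqw}) with the free terms
$f^{\theta }+f_{0}$ has a solution $u$ with $|u|_{\gamma }\leq CF$. For
$t\leq 0$ the function $v$ solves the same equation, so $u=v$ there by Lemma
\ref{max}. Thus $u(0,\cdot )=0$, and the restriction of $u$ to $E$ is the
required solution.

\subsection{Proof of Theorem \protect\ref{interior}}

We may assume that $|u|_{\beta }+\sup_{\theta }|f^{\theta }|_{\beta }\leq 1$.
Fix a smooth function $0\leq V\leq 1$ with $V=0$ on $\B_{3/4}$ and $V=1$ outside
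$\B_{7/8}$. For $r\in (0,1)$, Theorem \ref{whole} gives
$v\in C^{\gamma }(\R^{d})$ such that
\begin{equation}
\cI v=c\,(v-u)\ \text{ in }\R^{d},\qquad c=1+r^{-\alpha }V.  \label{pen}
\end{equation}
Below, the constants do not depend on $r$.

\emph{Step 1: }$|v-u|_{0}\leq Cr^{\beta }$. Suppose that $S=\sup (v-u)>0$. Fix
$\phi \in C_{0}^{\infty }(\B_{1/16})$ with $0\leq \phi \leq 1=\phi (0)$. We
denote mollifications by subscripts.

Assume that $S$ is attained at a point $x_{0}$ with $|x_{0}|\leq 15/16$. Let
\begin{equation*}
\varphi =v_{\eps}+(2|v_{\eps}-v|_{0}+\eps)\phi (\cdot -x_{0}).
\end{equation*}
Then $u-\varphi $ has a global minimum at some $x_{1}\in \B_{1}$, so
$\cI\varphi (x_{1})\leq 0$. As $\eps\rightarrow 0$, we have
$|\cI\varphi -\cI v|_{0}\rightarrow 0$ by (\ref{hold}), and
$(v-u)(x_{1})\rightarrow S$. This contradicts (\ref{pen}).

Consequently there is $x_{0}$ with $|x_{0}|>15/16$ and
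$(v-u)(x_{0})>S-r^{\beta }$. We have $|u_{r}-u|_{0}\leq r^{\beta }$, and
$|A^{\theta }u_{r}|_{0}\leq Cr^{\beta -\alpha }$ by (\ref{mom}). The function
$v-u_{r}+4r^{\beta }\phi (\cdot -x_{0})$ attains its maximum at some
$x_{1}\in x_{0}+\B_{1/16}$. At this point
\begin{equation*}
V=1,\qquad v-u\geq S-3r^{\beta },\qquad \cI v\leq Cr^{\beta -\alpha }.
\end{equation*}
So $S\leq Cr^{\beta }$ by (\ref{pen}). The bound for $u-v$ is obtained by
reversing the signs.

\emph{Step 2: }$|v|_{\beta }\leq C$. By Corollary \ref{apriori}, (\ref{pen}) and
Step 1,
\begin{equation*}
[v]_{\gamma }\leq Cr^{-\alpha }(1+[v]_{\beta }).
\end{equation*}
Also $[u_{r}]_{\gamma }\leq Cr^{-\alpha }$ and $[u_{r}]_{\beta }\leq 1$. The
rescaled inequality (\ref{interp}) gives
\begin{equation*}
[v-u_{r}]_{\beta }\leq \eps r^{\alpha }[v-u_{r}]_{\gamma }+C_{\eps}r^{-\beta
}|v-u_{r}|_{0}\leq C\eps(1+[v]_{\beta })+C_{\eps}.
\end{equation*}
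It remains to take $\eps$ small.

\emph{Step 3: localization.} Let $R_{n}=3/4-2^{-n-2}$, $n\geq 0$. Choose smooth
functions $0\leq \zeta _{n}\leq 1$ with $\zeta _{n}=1$ on $\B_{R_{n}}$, with
support in $\B_{R_{n}+2^{-n-4}}$, and with $C^{2}$-norms at most $C4^{n}$. Put
$M_{n}=|\zeta _{n}v|_{\gamma }$. Since $\zeta _{n}\geq 0$ and $c=1$ on
$\B_{3/4}$,
\begin{equation*}
\sup_{\theta }\left[ A^{\theta }(\zeta _{n}v)+\zeta _{n}(f^{\theta
}+u-v)-vA^{\theta }\zeta _{n}-\int \delta _{y}\zeta _{n}\,\delta _{y}v\,\nu
^{\theta }(dy)\right] =0\quad \text{in }\R^{d}.
\end{equation*}
Let $\rho \leq 2^{-n-4}$. For $|y|\leq \rho $ we may replace $v$ by
$\zeta _{n+1}v$ in the integrand, and its $C^{\beta }$-norm is at most
$C4^{n}|y|^{1+\alpha /2}M_{n+1}$. For $|y|>\rho $ this norm is at most $C4^{n}$,
by Step 2. Corollary \ref{apriori} and (\ref{mom}) give
\begin{equation*}
M_{n}\leq C4^{n}\left( \rho ^{1-\alpha /2}M_{n+1}+\rho ^{-\alpha }\right) .
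\end{equation*}
Let $N=4^{(2+\alpha )/(2-\alpha )}$ and
$\rho =(\eps4^{-n})^{2/(2-\alpha )}$. For a sufficiently small $\eps$ we get
\begin{equation*}
M_{n}\leq (2N)^{-1}M_{n+1}+CN^{n}.
\end{equation*}
Since $M_{n}\leq C4^{n}|v|_{\gamma }$, iteration gives $M_{0}\leq C$. Letting
$r\rightarrow 0$ and using Step 1, we conclude that
$|\zeta _{0}u|_{\gamma }\leq C$.

\section{Optimality of the exponent}

We now show that the restrictions on $\beta $ are not an artifact of the proof.

\begin{proposition}
\label{sharp}Let $d=1$. In each of the following two cases there are operators
$A^{\theta }$ with constant coefficients, and uniformly bounded, uniformly
Lipschitz functions $f^{\theta }$, such that the equation
\begin{equation}
u=\sup_{\theta }[A^{\theta }u+f^{\theta }]  \label{exeq}
\end{equation}
has the solution $u=\zeta U$, where $\zeta \in C_{0}^{\infty }(\R)$ equals $1$
near $0$.

\emph{(i)} $\alpha \in \lbrack 1,2)$, $0<\kappa \leq (2-\alpha )/2$,
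$U=|x|^{\alpha +\kappa }$, and $A^{\theta }\in \cL^{+}(\eta ,2)$ with
$\eta =2^{-9}(2-\alpha )\kappa $. The kernels satisfy \emph{(\ref{comp})} with
$\lambda =\eta $ and $\Lambda =C(\alpha )$.

\emph{(ii)} $\alpha \in (0,1)$, $U=|x|$, and
$A^{\theta }\in \cL(1/\alpha ,1/\alpha )$.
\end{proposition}

By Lemma \ref{max}, equation (\ref{exeq}) has no other solution in any of the
spaces $C^{\gamma }$. So, for small $\eta /K$, the exponent in Theorem
\ref{main}(ii) cannot exceed $C(\alpha )\eta /K$. The exponent in Theorem
\ref{main}(i) cannot exceed $1-\alpha $, and it is therefore exact for
$1/2\leq \alpha <1$.\medskip

\begin{proof}
(i) In this proof $\gamma =\alpha +\kappa $ and $\ell =(2-\gamma )/128$. Let
$A=A_{1}+\kappa \ell A_{0}$ with $b=0$. Here the L\'{e}vy measure of $A_{0}$ is
$|y|^{-1-\alpha }dy$, and that of $A_{1}$ is the uniform probability
distribution on $[-1,-1+\ell ]$. This operator, its dilations and their
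reflections satisfy the stated bounds. We claim that $W(x)=A\delta _{x}U(0)$
attains its maximum at a point other than $0$.

By symmetry and homogeneity, $A_{0}\delta _{x}U(0)=-c|x|^{\kappa }$ with
\begin{equation*}
c=\int_{0}^{\infty }\left[ 2+2y^{\gamma }-(1+y)^{\gamma }-|1-y|^{\gamma }
\right] \frac{dy}{y^{1+\alpha }}.
\end{equation*}
Since
$2(1\vee y^{\gamma })\leq (1+y)^{\gamma }+|1-y|^{\gamma }\leq 2(1+y^{2})^{\gamma /2}$,
the bracket is positive and at most $2(1\wedge y^{\gamma })$. So
$0<c\leq 4/\kappa $. As $A_{1}U$ is bounded, $W(x)\rightarrow -\infty $ when
$|x|\rightarrow \infty $.

Let $D(x,y)=U(x+y)-U(x)-U^{\prime }(x)y$. The function $4^{\gamma }-3^{\gamma }$
is convex on $[1,2]$, so it does not exceed $6\gamma -5$ there. Hence
\begin{equation*}
D(\tfrac{1}{4},-1)-D(0,-1)=4^{-\gamma }\left( 4\gamma -1+3^{\gamma
}-4^{\gamma }\right) \geq \frac{2-\gamma }{8}=16\ell .
\end{equation*}
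Moreover, $|\partial _{y}D(x,y)|\leq 4$ for $x\in \{0,\frac{1}{4}\}$ and
$y\in \lbrack -1,0]$. Therefore
\begin{equation*}
W(\tfrac{1}{4})\geq 16\ell -8\ell -4\ell >0=W(0),
\end{equation*}
and the claim follows.

Let $\Theta =[-2,2]\setminus \{0\}$. For $\theta \in \Theta $, a dilation of $A$,
followed if necessary by a reflection, gives an operator $A^{\theta }$ such that
$W^{\theta }(x)=A^{\theta }\delta _{x}U(0)$ has its maximum at $x=\theta $. Put
$H^{\theta }=W^{\theta }-W^{\theta }(\theta )$. By (\ref{hold}), these functions
are uniformly bounded and equicontinuous on $[-2,2]$. So
$\sup_{\theta }H^{\theta }=0$ on this whole interval.

Take $\zeta \in C_{0}^{\infty }((-2,2))$ with $\zeta \geq 0$ and $\zeta =1$ on
$[-1,1]$, and set
\begin{equation*}
u=\zeta U,\qquad f^{\theta }=u+\zeta H^{\theta }-A^{\theta }u.
\end{equation*}
Then (\ref{exeq}) holds, and the $f^{\theta }$ are continuous and uniformly
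bounded. For $x\neq 0$,
\begin{equation*}
(f^{\theta })^{\prime }=u^{\prime }+\zeta ^{\prime }H^{\theta }+\zeta
A^{\theta }U^{\prime }-A^{\theta }u^{\prime }.
\end{equation*}
For $|x|\geq 1/2$ each term is uniformly bounded, because $U^{\prime }$ is smooth
away from $0$ and grows like $|x|^{\gamma -1}$, where $\gamma -1<\alpha $. For
$|x|<1/2$ the sum equals $u^{\prime }+A^{\theta }(U-u)^{\prime }$, which is
uniformly bounded because $U-u$ is smooth.

(ii) Let $\Theta =\{+,-\}$ and
$\nu ^{\pm }(dy)=1_{\pm y>0}|y|^{-1-\alpha }dy$. The function
\begin{equation*}
H^{\pm }(x)=A^{\pm }\delta _{x}U(0)=\int_{0}^{\infty }\left( |x\pm
y|-|x|-y\right) \frac{dy}{y^{1+\alpha }}
\end{equation*}
is nonpositive and vanishes for $\pm x\geq 0$. So $H^{+}\vee H^{-}=0$, and we
finish as in (i).
\end{proof}

\section{Controlled martingale problem}

In this section $c^{\theta }=0$, the set $\Theta $ is a measurable space, and the
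coefficients and $f^{\theta }$ are jointly measurable in $(\theta ,z)$. For a
probability measure $q$ on $\Theta $ we write
$L^{q}=\int L^{\theta }q(d\theta )$ and $f^{q}=\int f^{\theta }q(d\theta )$.

Let $(s,x)\in E$. A solution of the \emph{controlled martingale problem} started
at $(s,x)$ consists of a filtered probability space, an adapted c\`{a}dl\`{a}g
process $X_{t}$, $s\leq t\leq T$, with $X_{s}=x$, and a progressively measurable
process $q_{t}$ with values in the probability measures on $\Theta $. It is
required that
\begin{equation*}
\varphi (X_{t})-\int_{s}^{t}L^{q_{r}}\varphi (r,X_{r})\,dr
\end{equation*}
be a martingale for every $\varphi \in C_{0}^{\infty }(\R^{d})$. The value
function is
\begin{equation*}
v(s,x)=\sup \mathbf{E}\left[ g(X_{T})+\int_{s}^{T}f^{q_{r}}(r,X_{r})\,dr
\right] ,
\end{equation*}
where the supremum is taken over all such solutions.

\begin{proposition}
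Under the hypotheses of Theorem \ref{main}, the function $v$ belongs to
$C^{\alpha +\beta }(E)$, and at every point of $E$
\begin{equation}
\partial _{t}v+\sup_{\theta }\left[ L^{\theta }v+f^{\theta }\right] =0,\qquad
v(T,\cdot )=g.  \label{back}
\end{equation}
For every $\eps>0$ there is a feedback control $q_{t}=q(t,X_{t})$, with $q$
continuous in total variation, that is $\eps$-optimal for all starting points.
\end{proposition}

\begin{proof}
By Theorem \ref{main} and time reversal, (\ref{back}) has a solution
$u\in C^{\gamma }(E)$. The martingale property extends in the usual way to smooth
compactly supported functions of $(t,x)$. It then extends to $u$ by
mollification and truncation, since by Lemma \ref{compact} all the terms
converge boundedly and pointwise. So for every solution of the controlled
martingale problem,
\begin{eqnarray}
&&\mathbf{E}\left[ g(X_{T})+\int_{s}^{T}f^{q_{r}}(r,X_{r})dr\right]
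\label{ver} \\
&=&u(s,x)+\mathbf{E}\int_{s}^{T}(\partial
_{t}u+L^{q_{r}}u+f^{q_{r}})(r,X_{r})\,dr.  \notag
\end{eqnarray}
The last integrand is nonpositive, and hence $v\leq u$.

The functions $\partial _{t}u+L^{\theta }u+f^{\theta }$ are bounded in
$C^{\beta }(E)$, and their supremum is zero. So there are a smooth, locally
finite partition of unity $(\phi _{i})$ on $E$ and controls $\theta _{i}$ such
that
\begin{equation*}
\partial _{t}u+L^{\theta _{i}}u+f^{\theta _{i}}\geq -\eps/T\qquad \text{on }
\operatorname{supp}\phi _{i}.
\end{equation*}
Let $q(z)$ assign the mass $\phi _{i}(z)$ to $\theta _{i}$, and let $\nu _{z}$
be the L\'{e}vy measure of $L^{q(z)}$ at $z$. By Assumptions A and B and
(\ref{mom}), the function
\begin{equation*}
z\mapsto \int \varphi (y)\frac{|y|^{2}}{1+|y|^{2}}\,\nu _{z}(dy)
\end{equation*}
is bounded and continuous for every bounded continuous $\varphi $. The drift
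relative to the truncation $y/(1+|y|^{2})$ is bounded and continuous as well.
Under these two conditions the martingale problem has a solution for every
starting point (Theorem 2.2 in \cite{St}). For any such solution the right side
of (\ref{ver}) is at least $u(s,x)-\eps$. Thus $v=u$, and $q$ is $\eps$-optimal.
\end{proof}

\end{document}
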